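\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sExt}{\mathcal{E}xt}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\adj}{adj}

\title{The slope of $\Mbar_{12}$}
\author{Claude}
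\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the moduli space of stable curves of genus $12$ has slope
$130/19$. The slope is attained by a new effective divisor, defined through the
Abel--Jacobi map of an intersection of two quadrics in $\PP^5$. It follows that
the log minimal model program for $\Mbar_{12}$ ends at $\alpha=1/10$.
\end{abstract}

\maketitle

\section{Introduction}

A general complex curve $C$ of genus $12$ carries $132$ pencils $A$ of degree
$7$. For each of them, the residual bundle $L=K_C\otimes A^{-1}$ embeds $C$ in
$\PP^5$ as a curve of degree $15$ lying on exactly two independent quadrics.
These cut out a smooth del Pezzo threefold $V$ of degree $4$, whose hyperplane
class we call $H$. On such a threefold, every $1$-cycle of degree $1$ is
rationally equivalent to exactly one line. Indeed, the Abel--Jacobi map is
injective on cycle classes of degree $0$ \cite{BS}, and it identifies the surface
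of lines with a torsor under the intermediate Jacobian \cite{Reid,Donagi}. The
pair $(C,A)$ therefore determines a line $\ell\subset V$ by the relation
\begin{equation}\label{eq:line}
[C]+[\ell]=4H^2\quad\text{in }\CH_1(V).
\end{equation}
In general $\ell$ is disjoint from $C$. The curves that meet $\ell$ for some
choice of $A$ form a divisor in $\M_{12}$.

Let $\delta=\sum\delta_i$ be the total boundary class. The slope $s(\Mbar_g)$
is the infimum of the rational numbers $s$ for which $s\lambda-\delta$ is
$\mathbb Q$-effective. It was introduced by Harris and Morrison, and for
$g\le11$ it was determined in \cite{HM,CR,Tan,FP}; see \cite{CFM} for a survey.
For large $g$ it has order $(\log g)^{-2}$ by \cite{BG}. Genus $12$ is the first
case that was left open. The known bounds were
\[
6.833\ldots=\frac{41}{6}\le s(\Mbar_{12})\le\frac{4415}{642}=6.876\ldots,
\]
the lower one due to Tan \cite{Tan} and the upper one to Farkas and Verra
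\cite{FV}.

We show here that neither bound is sharp, and that the divisor just described
computes the true value
\[
s(\Mbar_{12})=\frac{130}{19}=6.842\ldots
\]
(Theorem \ref{thm:main}). Section \ref{sec:codim1} controls the degenerations of
$V$ along divisors in moduli. In Section \ref{sec:families} we build two test
families. Both use the correspondence between curves of degree $15$ and genus
$12$ on $V$ and rank $3$ bundles, which appears in the work of Cho, Kim and Lee
on Ulrich bundles \cite{CKL}. The first family recovers Tan's bound. For the
second we degenerate the bundle to a sum of three twisted ideal sheaves of lines.
This family has slope $130/19$ and covers a locus of codimension $6$, whose normal
bundle is positive on it. In Section \ref{sec:slope} we deduce the lower bound,
and then compute the class of the divisor.

\section{The threefold $V$ in codimension 1}\label{sec:codim1}

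Let $\cG$ be the stack of smooth curves of genus $12$ with a $g^1_7$, and let
$\varphi\colon\cG\to\M_{12}$ be the forgetful map. The stack $\cG$ is smooth and
irreducible of dimension $33$ (see \cite{AC} and \cite[Chapter XXI]{ACG}). In
this section $C$ is a general point of $\M_{12}$, or of an arbitrary prime
divisor in $\M_{12}$. We let $A$ be any element of $W^1_7(C)$ and put
$L=K_C\otimes A^{-1}$.

\begin{lemma}\label{lem:BN}
Every line bundle $N$ on $C$ satisfies $h^0(N)h^1(N)\le12$. The bundle $A$ is a
base point free pencil, and the Petri map
$\mu\colon H^0(A)\otimes H^0(L)\to H^0(K_C)$ has kernel of dimension at most
$1$. The bundle $L$ embeds $C$ in $\PP^5$. The image has no $4$-secant line and
lies on no quadric of rank at most $3$.
\end{lemma}
\begin{proof}
Curves having a linear series with Brill--Noether number at most $-2$ form a
locus of codimension at least $2$ \cite{EH}. Thus $h^0(N)h^1(N)\le13$, and
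equality is impossible because $13$ is prime and a special bundle has at most
$12$ sections. In particular $C$ has no $g^1_6$, $g^2_9$ or $g^3_{11}$. This
gives the statements on base points, very ampleness and secant lines.

The kernel of $d\varphi$ at $(C,A)$ has the same dimension as $\ker\mu$. The
locus where $d\varphi$ has rank at most $31$ has image of dimension at most $31$,
so $\dim\ker\mu\le1$. Finally, the ruling of a rank $3$ quadric through $C$
would give $L=A'^2(p)$ with $A'\in W^1_7(C)$. The Petri map of $A'$ would then
have kernel $H^0(K_C\otimes A'^{-2})=H^0(A(p))$, of dimension at least $2$.
\end{proof}

We call $(C,A)$ \emph{quadratically normal} if $\Sym^2H^0(L)\to H^0(L^2)$ is
surjective, and we assume this for the rest of the section. Lemma
\ref{lem:normal} will show that the assumption always holds. As $h^0(L^2)=19$,
the curve lies on exactly a pencil of quadrics $\langle q_1,q_2\rangle$, with
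base locus $V$.

\begin{lemma}\label{lem:canonical}
The scheme $V$ is an integral threefold with canonical singularities, and
$C\not\subset\Sing V$.
\end{lemma}
\begin{proof}
The quadrics are irreducible, so $V$ is a complete intersection. A component
containing $C$ is nondegenerate and so has degree at least $3$. A nondegenerate
threefold of degree $3$ lies on three quadrics. Hence $V$ is integral.

Every singular point of $V$ lies on the vertex of a member of the pencil, and
these vertices are points or lines. If $C\subset\Sing V$, we thus obtain a map
$C\to\PP^1$ whose general fibre is collinear. Its degree is at most $3$,
contrary to Lemma \ref{lem:BN}.

Suppose that $\Sing V$ contains a surface. A general curve section of $V$ is
integral of arithmetic genus $1$, so this surface is a plane
$\{x_1=x_2=x_3=0\}$. On it, $(\partial q_i/\partial x_j)$ is a $2\times3$ matrix
of linear forms of rank at most $1$. After a change of bases, either its second
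row or its last two columns vanish. In the first case $q_2$ has rank at most $3$.
In the second case $q_i=x_1l_i+r_i(x_2,x_3)$, and again some member of the
pencil has rank at most $3$. Therefore $\dim\Sing V\le1$.

Let $p\in\Sing V$, and suppose that one of the quadrics is smooth at $p$. Then
$V$ is a hypersurface in this quadric, cut out by a member that is singular at
$p$. The latter has rank at least $4$, so the local equation has quadratic part
of rank at least $2$. The singularity is thus $xy=g(z,w)$ with $g\ne0$, which
is canonical.

If both quadrics are singular at $p$, then $V$ is a cone over a quartic surface
$Y\subset\PP^4$ with isolated singularities. The surface is not a cone, since
a pencil of quadrics in four variables has a member of rank at most $3$. The
preceding argument shows that $Y$ has only $A_n$ singularities. As
$K_Y=\cO_Y(-1)$, the blowup of the vertex is crepant, and $V$ is canonical.
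\end{proof}

Let $N'$ be the kernel of the map $N_{C/\PP^5}\to L^2\oplus L^2$ given by $dq_1$
and $dq_2$. The cokernel is a torsion sheaf, and we let $J$ be the effective
divisor on $C$ recording its lengths. Then $N'$ has rank $2$ and
$\det N'=K_C\otimes L^2(J)$.

\begin{lemma}\label{lem:vanishing}
For every $p\in C$ we have $H^1(N'(-J-p))=0$.
\end{lemma}
\begin{proof}
By Serre duality we must show that $H^0(N'\otimes L^{-2}(p))=0$. We adapt an
argument of Wahl \cite{Wahl}, and begin by bounding the syzygies of $C$.

By Green's duality theorem \cite{Green}, $K_{i,q}(C,L)=0$ for $q\ge4$, and
$K_{i,3}(C,L)$ is dual to the kernel of
\[
\textstyle\bigwedge^{4-i}H^0(L)\otimes H^0(A)\longrightarrow
\bigwedge^{3-i}H^0(L)\otimes H^0(K_C).
\]
The contractions of a nonzero element of this kernel with
$\bigwedge^{3-i}H^0(L)^\vee$ span a subspace of $\ker\mu$ of dimension at least
$4-i$. So $K_{i,3}(C,L)=0$ for $i\le2$. It follows that $C$ is projectively
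normal, and that its ideal has generators of degree at most $3$ and relations of
degree at most $4$. The ideal $\mathfrak a$ of $C$ in the homogeneous coordinate
ring $R$ of $V$ is therefore generated by cubics, with linear relations.

A section of $N'\otimes L^{-2}(p)$ is a homomorphism $I_{C/V}\to L^{-2}(p)$. It
sends $\mathfrak a_3$ to $H^0(L(p))$, which equals $H^0(L)=R_1$ because $A$ has
no base points. As $R_2\to H^0(L^2)$ is injective, the linear relations are
respected in $R$. We obtain an $R$-linear map $\mathfrak a\to R$ of degree $-2$.
But $\mathfrak a$ has grade $2$, so $\Hom_R(\mathfrak a,R)=R$ and the map is
zero.
\end{proof}

\begin{proposition}\label{prop:nodal}
Let $\mathcal D\subset\cG$ be a prime divisor that maps onto a divisor in
$\M_{12}$. Suppose that its general point $(C,A)$ is quadratically normal. Then
$V$ is smooth, or its only singularity is a node not on $C$. Moreover, the map
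$C\mapsto V$ from the Hilbert scheme to the Grassmannian $\Gr(2,21)$ of pencils
of quadrics is smooth at $C$.
\end{proposition}
\begin{proof}
Take a resolution $\widetilde V\to V$ that is an isomorphism over the smooth
locus, and identify $C$ with its proper transform. Its normal bundle
$\widetilde N$ in $\widetilde V$ is a subsheaf of $N'$. Comparing determinants,
we see that the lengths of $N'/\widetilde N$ are given by the divisor $J+J'$,
where $J'=K_{\widetilde V/V}|_C$. By Lemma \ref{lem:canonical}, $J'$ is
effective.

Set $D=J$ if $J'=0$, and otherwise $D=J+p$ for a point $p$ of $J'$. The sheaf
$(N'/\widetilde N)\otimes\cO_D$ has length at least $\deg D$. By Lemma
\ref{lem:vanishing}, $H^0(N')$ surjects onto its sections, and
$h^0(N')=30+\deg J$. Hence
\[
h^0(\widetilde N)\le30,\quad\text{with strict inequality if }J'\ne0.
\]

The embedded curves coming from $\mathcal D$ form a family of dimension
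$32+35=67$. Let $c$ be the codimension of its image in the $38$-dimensional
Grassmannian. Then $C$ is a general member of a family of curves on $V$ of
dimension $29+c$. A dense open part of this family lifts to $\widetilde V$, so
$29+c\le h^0(\widetilde N)$ and $c\le1$.

If $V$ is singular, it is thus a general point of the discriminant hypersurface,
and has a single node. In this case $h^0(\widetilde N)=30$, so $J'=0$. The blowup
of a node has discrepancy $1$, so $C$ misses the node. In either case $J=0$, and
$H^1(N')=0$ gives the last assertion.
\end{proof}

\section{Test families}\label{sec:families}

We first record the intersection numbers attached to a family of curves on
threefolds of degree $4$. Let $B$ be a smooth projective curve, $W$ a bundle of
rank $6$ on $B$, and $I\subset\Sym^2W$ a subbundle of rank $2$ cutting out a
family of threefolds $\pi\colon\sV\subset\PP(W)\to B$. Let $f$ be the class of a
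fibre. We \emph{normalize} the hyperplane class $H$ by adding a rational multiple
of $f$ so that $\deg W=0$; after a base change this is an ordinary twist of $W$.
With this normalization we put $s=-\deg I$.

Let $\sC\subset\sV$ be a flat family of local complete intersection (lci) curves,
contained in the smooth locus of $\pi$, with relative dualizing class $\omega$.
We write
\[
\lambda=\deg R\pi_*\cO_\sC,\quad \kappa=\omega^2,\quad\delta=12\lambda-\kappa,
\quad d=H^2\cdot\sC.
\]

\begin{lemma}\label{lem:numbers}
On $\sV$ we have $H^4=2s$, and the following hold.
\begin{enumerate}
\item[(i)] If $\sC$ is a family of lines, then $\sC^2=d+2s$.
\item[(ii)] If all fibres have degree $15$, genus $12$ and $H^*(I_{C/V}(2))=0$,
then
\[\sC^2=7d-24s+14\lambda-2\delta.\]
\item[(iii)] If in addition every fibre is embedded by a complete linear system
and has $\omega_C(-1)$ globally generated, then $3s-d=13\lambda-2\delta$.
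\end{enumerate}
\end{lemma}
\begin{proof}
The class of $\sV$ is $(2H+sf/2)^2$, which gives $H^4=2s$. The relative tangent
bundle has total Chern class $(1+H)^6(1+2H+sf/2)^{-2}$, so $c_1=2H-sf$ and
$c_2=3H^2$. By Riemann--Roch for lci morphisms, the virtual tangent bundle of
$\sC/B$ has Chern classes $-\omega$ and $\delta$. Put $e=H\cdot\omega$. For
fibres of genus $g$, the self-intersection formula now gives
\[
\sC^2=c_2(N_{\sC/\sV})=3d+2e-(2g-2)s+\kappa-\delta.
\]
For lines we have $e=-d$ and $\kappa=\delta=0$, which proves (i). In case (ii),
$R\pi_*\cO_\sC(2H)=\Sym^2W/I$. Taking degrees gives $\lambda+2d-e=s$, and the
formula follows.

In case (iii), let $A=\omega-H$. The rank $2$ bundle $\pi_*\cO_\sC(A)$ is dual
to $R^1\pi_*\cO_\sC(H)$, so its degree is $u=\lambda+(d-e)/2$. Its pullback
surjects onto $\cO_\sC(A)$, whence $A\cdot(uf-A)=0$. This says that
$\kappa-2e+d=7u$. Substituting $e=\lambda+2d-s$ gives the claim.
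\end{proof}

One of our families will contain unstable curves. Let $\cU$ be the stack of
connected reduced lci curves of arithmetic genus $12$ with nef dualizing sheaf.
It is smooth, and the singularities of such a curve deform independently. In the
versal deformation of an isolated lci singularity, the general singular fibre
has a single node \cite{Looijenga}. Hence the complement of $\Mbar_{12}$ in $\cU$
has codimension at least $2$. The classes $\lambda$ and
$\delta=13\lambda-c_1(R\pi_*\omega^{\otimes2})$ extend to $\cU$, with the degrees
used above, and so does every section of $a\lambda-b\delta$.

Let $\cP$ be the stack of exact sequences
\begin{equation}\label{eq:F}
0\longrightarrow S\otimes\cO_V\longrightarrow F\longrightarrow I_{C/V}(3)
\longrightarrow0.
\end{equation}
Here $V$ is a complete intersection of two quadrics in a $\PP^5$, the vector
space $S$ has dimension $2$, and $C\in\cU$ is a curve of degree $15$ in the
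smooth locus of $V$. The coherent sheaf $F$ is required to satisfy
\begin{equation}\label{eq:coh}
H^*(F(-1))=H^*(F(-2))=0,\qquad H^{>0}(F)=0,\qquad\Ext^2(F,F)=0.
\end{equation}
These are open conditions on the triple $(V,F,S\to H^0(F))$. The last two show
that $\cP$ is smooth.

The first condition gives $H^*(I_{C/V}(2))=0$. It also shows that $C$ is embedded
by a complete linear system, that $H^0(\omega_C(-1))=S^\vee$, and that
\eqref{eq:F} is the universal extension of $I_{C/V}(3)$ by $\cO_V$. So the
embedded curve determines $V$ and $F$, and every small deformation of
$C\subset\PP^5$ lifts to $\cP$.

\begin{lemma}\label{lem:split}
Let $V$ be smooth or have a single node. Let $\ell_1,\ell_2,\ell_3$ be disjoint
lines in its smooth locus, with ideal sheaves $I_i$ and normal bundles $N_i$. Then
$F=\bigoplus I_i(1)$ satisfies \eqref{eq:coh}, and there are natural isomorphisms
\[
\Ext^1(I_i,I_i)=H^0(N_i),\qquad\Ext^1(I_i,I_j)=H^0(\det N_i)\cong\mathbb C
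\quad(i\ne j).
\]
A general $S\in\Gr(2,H^0(F))=\Gr(2,12)$ defines a point of $\cP$. If $V$ is
smooth, this holds for all $S$ outside a subset of codimension at least $2$.
\end{lemma}
\begin{proof}
The statements on the cohomology of $F$ are immediate. The bundle $N_i$ is
$\cO^2$ or $\cO(1)\oplus\cO(-1)$. We have $\Ext^1(I_i,\cO_V)=H^0(\det N_i)$ and
$\Ext^2(I_i,\cO_V)=0$. For $j\ne i$, $\Ext^*(I_i,\cO_{\ell_j})$ is $\mathbb C$ in
degree $0$. For $j=i$, it is $H^0(N_i)$ in degree $0$, and $\Ext^1(I_i,\cO_V)$
maps isomorphically onto the part of degree $1$. Applying $\Hom(I_i,-)$ to
$0\to I_j\to\cO_V\to\cO_{\ell_j}\to0$ gives the stated groups and
$\Ext^2(F,F)=0$.

Put $V'=V\setminus\bigcup\ell_i$, and consider the following conditions on $S$.
\begin{enumerate}
\item[(a)] The cokernel of $S\otimes\cO_V\to F$ is locally generated by two
elements.
\item[(b)] For each $i$, the map
$S\otimes\cO_{\ell_i}\to\bigoplus_{j\ne i}I_j(1)|_{\ell_i}$ is generically
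bijective.
\item[(c)] Every nonzero section in $S$ has finitely many zeros on $V'$, and for
a general one they are reduced.
\end{enumerate}
Under these conditions the degeneracy locus $C$ is a generically reduced curve.
Indeed, $C\cap V'$ maps to $\PP(S)$, with the zero schemes in (c) as fibres. The
sheaf $F$ has homological dimension $1$, so by the Hilbert--Burch theorem the
cokernel is $I_{C/V}(3)$. By (a) the curve is lci, and hence reduced. From
\eqref{eq:F} we find that it has degree $15$ and genus $12$, and it is connected
because $H^1(F(-3))=0$. Dualizing \eqref{eq:F} gives an exact sequence
\begin{equation}\label{eq:dual}
S^\vee\otimes\cO_V\longrightarrow\omega_C(-1)\longrightarrow\sExt^1(F,\cO_V)
\longrightarrow0,
\end{equation}
whose last term is $\bigoplus\cO_{\ell_i}(-1)$. Thus $\omega_C$ is nef.

Since $F$ is globally generated, Bertini's theorem shows that a general $S$
satisfies (a) and (b), and that $C\cap V'$ is then a smooth curve missing the
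node. This suffices for the argument just given.

Now let $V$ be smooth. Condition (a) fails in codimension $6-3$ on $V'$ and in
codimension $3-1$ on the lines. Condition (b) fails in codimension $3$. A general
section of $F$ has reduced zeros on $V'$, and the lines contained in a given
hypersurface of $\PP^{11}$ have codimension at least $2$ in $\Gr(2,12)$. So it
remains to show that the sections $(h_1,h_2,h_3)$ with infinitely many zeros on
$V'$ have codimension at least $3$.

Linear dependence of the linear forms $h_i$ has codimension $4$. Otherwise they
define a plane, and it must contain a line or a smooth conic of $V$ meeting $V'$.
Here we use that the degree of every surface in $V$ is divisible by $4$. A line
that meets exactly $k$ of the $\ell_i$ imposes $6-k$ conditions. Such lines move
in dimension $2$ for $k=0$, and in dimension at most $1$ for $k=1,2$. For $k=3$
there are finitely many, since otherwise they would sweep out a quadric surface.
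The plane of a smooth conic imposes $9-k$ conditions if it meets $k$ of the
$\ell_i$. It lies on a quadric of the pencil. The planes on these quadrics form
an irreducible family of dimension $4$, whose general member misses $\ell_1$. In
all cases the codimension is at least $3$.
\end{proof}

Let $\cP_0$ be the stack of points of $\cP$ as in the lemma, together with a
decomposition $F=\bigoplus I_i(1)\otimes\Lambda_i$, where the $\Lambda_i$ are
one-dimensional vector spaces. It is smooth and irreducible. By the lemma,
$\cP_0\to\cP$ is unramified. On a family of lines $\sL_i\subset\sV$, its normal
bundle is
\begin{equation}\label{eq:normal}
\mathcal N=\bigoplus_{i\ne j}\pi_*(\det N_{\sL_i/\sV})\otimes\Lambda_i^{-1}
\otimes\Lambda_j.
\end{equation}
From now on we replace $\cP$ by its connected component containing the image of
$\cP_0$.

\begin{lemma}\label{lem:dominant}
At a general point of $\cP$, the threefold $V$ is smooth, $F$ is locally free and
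globally generated, and $(C,\omega_C(-1))$ is a general point of $\cG$.
\end{lemma}
\begin{proof}
Smoothness of $V$ and global generation are open conditions. A nonsplit extension
of $I_i$ by $I_j$, with $j\ne i$, is locally free along $\ell_i$, because its
class generates $\sExt^1(I_i,I_j)=\det N_i$ at every point. So in a small
neighbourhood of a split point, the sheaves that fail to be locally free near
$\ell_i$ form a proper analytic subset. As this holds for each $i$, the general
$F$ is locally free. The general $C$ is then smooth by Bertini's theorem. Since
all its small deformations in $\PP^5$ lift to $\cP$, we obtain a dense subset of
$\cG$.
\end{proof}

\begin{lemma}\label{lem:T1}
For general $(V,F)$, a general line $T_1\subset\Gr(2,H^0(F))$ lies in $\cP$, and
$\cP\to\cU$ is smooth along it. It parameterizes irreducible curves with at most
one node, and
\[
T_1\cdot\lambda=18,\qquad T_1\cdot\delta_0=123.
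\]
It can be chosen to avoid any given subset of codimension $2$ in $\Mbar_{12}$,
and to meet any given reduced divisor transversally.
\end{lemma}
\begin{proof}
For a split sheaf on a smooth $V$, a general line lies in $\cP$ by Lemma
\ref{lem:split}. By openness the same holds for general $F$.

The connecting map
$H^1(\cO_C)=H^2(I_{C/V})\to S\otimes H^3(\cO_V(-3))$ of \eqref{eq:F} is dual to
the Petri map of $C$, and its kernel is $H^2(F(-3))$. This group depends only on
$F$. It vanishes for general $F$ by Lemma \ref{lem:dominant} and the
Gieseker--Petri theorem. So the Petri map is bijective for every curve of $\cP$
obtained from $F$, and $H^*(F(-3))=0$. The Euler sequence gives
$H^1(T_{\PP^5}|_C)=0$. Hence $\cP\to\cU$ is smooth at all these curves, and the
last assertion follows from Bertini's theorem.

In particular, the members of $T_1$ have at most one node. By \eqref{eq:dual},
$\omega_C(-1)$ is globally generated. Then so is $\omega_C$, which excludes a
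separating node.

On $V\times\PP^1$ we have $s=0$ and an exact sequence
\[
0\longrightarrow\cO\oplus\cO(-f)\longrightarrow F\longrightarrow I_\sC(3H+f)
\longrightarrow0.
\]
It gives $\sC=c_2(F)+3Hf$, so $d=12$. As $\deg R\pi_*\cO(-3H-kf)=6k$, it also
gives $\lambda=-\deg R\pi_*I_\sC=6+12=18$. Lemma \ref{lem:numbers}(iii) now
yields $\delta=123$.
\end{proof}

\begin{lemma}\label{lem:T2}
Through a general point of $\cP_0$ there passes a family
$T_2\colon\PP^1\to\cP_0$ with
\[
T_2\cdot\lambda=38,\qquad T_2\cdot\delta=260,\qquad
T_2^*\mathcal N=\cO(2)^{\oplus6}.
\]
\end{lemma}
\begin{proof}
We first construct the threefolds. Write the points of $\PP^3$ as $2\times2$
matrices $z$, and let $Q=\{\det z=0\}=\{xy^T\}\cong\PP^1\times\PP^1$. A column
$\alpha(z)$ of two quadratic forms defines
\[
V=\Big\{z\binom uv=\alpha(z)\Big\}\subset\PP^5,\qquad
\Gamma=\{x\wedge\alpha(xy^T)=0\}\in|\cO_Q(3,2)|.
\]
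The threefold $V$ is smooth along the line $\ell_0=\{z=0\}$. A general pair of a
threefold and a line has this form, and every curve in $|\cO_Q(3,2)|$ occurs. The
ideal of $\Gamma$ in $\PP^3$ is generated by the maximal minors of
$(z\,|\,\alpha)$. Projection from $\ell_0$ therefore identifies the blowup of $V$
along $\ell_0$ with the blowup of $\PP^3$ along $\Gamma$. The curve $\Gamma$ has
genus $2$ and canonical class $K=\cO(1,0)$. We put $M=\cO(0,1)$.

Let $\alpha_t$ be general and linear in $t\in\PP^1$. Every $\Gamma_t$ is
irreducible with at most one node, so every $V_t$ has at most one node. The total
space of the pencil $\Gamma_t$ is smooth, and hence so is the total space $\sV$
of the $V_t$. Let $h$ be the class on $\sV$ of which the entries of $z$ are
sections. Then $u$ and $v$ are sections of $h+f$, the two equations have class
$2h+f$, and $\pi_*\cO(h)=\cO^4\oplus\cO(-1)^2$. It follows that
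\[
h^4=-4,\qquad\omega_{\sV/\PP^1}=-2h,\qquad H=h+f/3,\qquad s=2/3.
\]

Next we construct the lines. Divide the $12$ base points of the pencil $\Gamma_t$
into three sets $P_1,P_2,P_3$ of four points, and let $\{i,j,k\}=\{1,2,3\}$. The
set $P_j\cup P_k$ consists of eight general points of $Q$, so it lies on a unique
elliptic quartic $E_i\subset Q$. Residually to these points, $\Gamma_t$ cuts a
divisor $D_i(t)$ of degree $2$ on $E_i$. The $D_i(t)$ form a general $g^1_2$.
Hence the lines $m_i(t)$ that they span form one ruling of a smooth quadric
$Q_i\ne Q$. On $\Gamma_t$ we have
\begin{equation}\label{eq:D}
D_i\sim P_i-K,\qquad D_1+D_2+D_3\sim2M.
\end{equation}
On $Q_i$, the column $\adj(z)\alpha_t(z)$ vanishes along $E_i=\{\det z=0\}$.
Setting $(u,v)^T=\adj(z)\alpha_t(z)/\det z$ therefore lifts $Q_i$ to a family of
lines $\sL_i\subset\sV$. Since $\sV$ and $\sL_i\to\PP^1$ are smooth, each line
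$\ell_i(t)$ lies in the smooth locus of $V_t$.

We claim that the $\sL_i$ are disjoint. Triples $(\Gamma,P_i,P_j)$ depend on $19$
parameters, and each extends to at most a $2$-dimensional family of pencils. The
triples with $P_i\sim P_j$ have codimension $2$. So do those for which $\Gamma$
is nodal and a section of $P_i-K$ vanishes at the node. As pencils depend on $20$
parameters, neither occurs in a general pencil. Thus for all $t$ the $D_i(t)$ are
distinct and lie in the smooth locus of $\Gamma_t$.

Suppose that $\ell_i(t)$ and $\ell_j(t)$ meet. As $m_i(t)\ne m_j(t)$, their union
projects isomorphically onto the plane conic $m_i(t)\cup m_j(t)$. The equations
of $V_t$ show that the intersection of this conic with $Q$ is a subscheme of
$\Gamma_t$. Hence $D_i+D_j$ lies in a plane, and $K+M-D_i-D_j\sim P_k-M$ has a
section. This class has degree $1$, so by Riemann--Roch $K+M-P_k$ has a section
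too. Then the four general points $P_k$ are coplanar, which is absurd. This
proves the claim.

Now put $\sF=\bigoplus I_{\sL_i}(h+f)$. The summand $\cO^4$ of $\pi_*\cO(h)$
surjects onto $\pi_*\cO_{\sL_i}(h)=\cO(1)^2$ with kernel $\cO(-1)^2$. So
$\pi_*I_{\sL_i}(h)=\cO(-1)^4$, and $\pi_*\sF$ is trivial of rank $12$. By Lemma
\ref{lem:split}, the pairs in $\Gr(2,12)\times\PP^1$ that do not define a point
of $\cP$ have codimension at least $2$. A general constant subspace $S$ therefore
gives a map $T_2\colon\PP^1\to\cP_0$, with
\[
0\longrightarrow\cO_\sV^2\longrightarrow\sF\longrightarrow I_\sC(3h+3f)
\longrightarrow0.
\]

We check that these families pass through a general point of $\cP_0$. For general
$t$ the triple $(\Gamma,D_1,D_2)$ is general, and hence so is
$(V,\ell_0,\ell_1,\ell_2)$. On the blowup of $\PP^3$ along $\Gamma$, let $l$ be
the class of a general line and $\Xi$ the exceptional divisor. For a divisor $D$
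on $\Gamma$, write $\langle D\rangle$ for its preimage in $\Xi$. We have
$\Xi^2=-5l+\langle5K+4M\rangle$, and $H$ is the class of the cubics through
$\Gamma$. So $H^2=4l-\langle K+2M\rangle$. The line $\ell_i$ has class
$l-\langle D_i\rangle$, and a ruling of $Q$ of class $l-\langle K\rangle$ maps
isomorphically onto $\ell_0$. By \eqref{eq:D},
\[
[\ell_0]+[\ell_1]+[\ell_2]+[\ell_3]=H^2\quad\text{in }\CH_1(V).
\]
Any three of the lines thus determine the fourth, and $(V,\ell_1,\ell_2,\ell_3)$
is general. Finally, $S$ restricts to a general subspace on $V$.

It remains to compute degrees. From $\omega_{\sL_i/\PP^1}=-2h+2f$ we get
$\det N_{\sL_i/\sV}=2f$. The three $\Lambda_i$ are equal, so \eqref{eq:normal}
gives $T_2^*\mathcal N=\cO(2)^{\oplus6}$. By relative duality, the complexes
\[
R\pi_*\cO_\sV(-2h-2f),\qquad R\pi_*\cO_{\sL_i}(-2h-2f),\qquad
R\pi_*\cO_\sV(-3h-3f)
\]
have degrees $2$, $4$ and $16$. Hence
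$\lambda=-\deg R\pi_*I_\sC=2\cdot16-3(2-4)=38$.

The class of $\sC$ is $c_2(\sF)=3(h+f)^2+\sum\sL_i$. We have $h^2\cdot\sL_i=2$,
so $h^2\cdot\sC=18$ and $d=18+\frac23\cdot15=28$. Lemma \ref{lem:numbers}(i)
gives $\sL_i^2=\frac83+\frac43=4$. Together with $(h+f)^4=12$ and
$(h+f)^2\cdot\sL_i=4$, this yields $\sC^2=108+72+12=192$. By Lemma
\ref{lem:numbers}(ii),
\[
192=196-16+532-2\delta,
\]
so $\delta=260$.
\end{proof}

\section{The slope of $\Mbar_{12}$}\label{sec:slope}

\begin{proposition}\label{prop:lower}
If $a\lambda-b\delta$ is effective on $\Mbar_{12}$, then $19a\ge130b$.
\end{proposition}
\begin{proof}
A nonzero section of $a\lambda-b\delta$ extends to $\cU$. Its pullback to $\cP$
is nonzero by Lemma \ref{lem:dominant}. Let $k\ge0$ be its order of vanishing
along $\cP_0$. Its leading term is a nonzero section of
$\cO(a\lambda-b\delta)\otimes\Sym^k\mathcal N^\vee$ on $\cP_0$. By Lemma
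\ref{lem:T2}, this section stays nonzero on some $T_2$. There the bundle is a sum
of line bundles of degree $38a-260b-2k$, so $38a-260b\ge0$.
\end{proof}

To pass from $\delta_0$ to $\delta$, we use \cite[Theorem 1.1]{FP}. If the closure
of an effective divisor in $\M_{12}$ has class $a\lambda-\sum b_i\delta_i$, then
$b_1\ge12b_0-a$, and $b_i\ge(6i+18)b_0-(i+1)a$ for $2\le i\le6$. In particular,
\begin{equation}\label{eq:FP}
a\le7b_0\quad\Longrightarrow\quad a\lambda-b_0\delta\text{ is effective}.
\end{equation}
We can now remove the assumption made in Section \ref{sec:codim1}.

\begin{lemma}\label{lem:normal}
Let $C$ be a general point of a prime divisor $D\subset\M_{12}$. Then $(C,A)$ is
quadratically normal for every $A\in W^1_7(C)$.
\end{lemma}
\begin{proof}
Suppose that this fails for some $A$. Following Voisin \cite{Voisin}, we use a
rank $2$ bundle to show that it fails for every $A'\in W^1_7(C)$. A nonzero
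functional on $H^0(L^2)$ that kills the image of $\Sym^2H^0(L)$ defines a nonsplit
extension $0\to A\to E\to L\to0$ with $h^0(E)=8$. Every line subbundle of $E$ has
degree at most $14$. As $\det E=K_C$, the base point free pencil trick and
Riemann--Roch give
\[
16\le h^0(E\otimes A'^{-1})+h^0(E\otimes A')=2h^0(E\otimes A'^{-1})+14.
\]
So $A'$ injects into $E$. Its saturation $N$ satisfies $h^0(N)\ge2$,
$h^0(N)+h^1(N)\ge8$ and $\deg N\le14$. By Lemma \ref{lem:BN} this forces
$h^0(N)=2$ and $h^1(N)=6$, that is, $N=A'$. Thus $E$ is a nonsplit extension of
$K_C\otimes A'^{-1}$ by $A'$ in which all sections lift, and $(C,A')$ is not
quadratically normal.

Consequently, a dense open subset of $D$ has empty preimage in $\cP$. The map
$\cP\to\cU$ is smooth, and hence open, along $T_1$. So $T_1$ is disjoint from the
closure of $D$, whose class must then satisfy $18a=123b_0$. By \eqref{eq:FP}, we
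get an effective divisor of slope $41/6<130/19$. This contradicts Proposition
\ref{prop:lower}.
\end{proof}

\begin{proposition}\label{prop:class}
The curves that meet the line $\ell$ of \eqref{eq:line} for some pencil $A$ form,
with suitable multiplicities, an effective divisor in $\M_{12}$. Its closure has
class
\[
132\,(130\lambda-19\delta_0)-\sum_{i=1}^6b_i\delta_i.
\]
\end{proposition}
\begin{proof}
We first extend $\varphi$ to a proper map over the irreducible curves with one
node, by allowing $A$ to be a torsion-free sheaf of rank $1$. A general curve of
genus $11$ has no $g^1_6$. So over a general point of $\Delta_0$, every such $A$
is a base point free pencil. It is given by a degree $7$ cover of $\PP^1$ by the
normalization, together with two points in one fibre. The Hurwitz space is
irreducible and its general cover has monodromy group $S_7$. Hence only one
component of $\varphi^{-1}(\Delta_0)$ dominates $\Delta_0$. By Lemma
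\ref{lem:T1}, it contains the nodal members of $T_1$. At its general point,
therefore, $\varphi$ is \'etale, $V$ is smooth, and $C$ satisfies the hypotheses
of Lemma \ref{lem:numbers}(iii).

Combine this with Lemma \ref{lem:normal} and Proposition \ref{prop:nodal}. After
removing $\Delta_1,\dots,\Delta_6$ and a subset of codimension at least $2$ from
$\Mbar_{12}$, we obtain a finite map $\varphi\colon\cG^\circ\to\M^\circ$ of degree
$132$ between smooth varieties, with the following properties. Over $\cG^\circ$
there are families $\sC\subset\sV$ whose fibres satisfy the hypotheses of Lemma
\ref{lem:numbers}(iii). Each threefold has at most one node, and the discriminant
of $\sV$ is reduced.

The line \eqref{eq:line} on the geometric generic fibre is unique, so it is
defined over the function field. Removing another subset of codimension at least
$2$, we may assume that it extends to a family $\sL\subset\sV$. The general $C$
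is disjoint from $\ell$. Indeed, $[C]=c_2(F)$ shows that $\ell$ depends only on
$F$, and two general sections of the globally generated rank $3$ bundle $F$ are
independent along a given line. Thus $\sC$ and $\sL$ meet properly. The
pushforward $Z$ of $\sC\cdot\sL$ is an effective divisor on $\cG^\circ$, and the
divisor of the statement is $\varphi_*Z$.

Let $T\to\M^\circ$ be either a general family $T_1$, or a general complete
intersection curve in the Satake compactification of $\M_{12}$. The latter has
$\lambda>0$ and $\delta_0=0$, so these two families determine the coefficients of
$\lambda$ and $\delta_0$. Both meet the branch divisor of $\varphi$ and the image
of the discriminant transversally at general points. So
$T\times_{\M^\circ}\cG^\circ$ is a smooth complete curve, over which the total
space of $\sV$ is smooth. It suffices to prove that
$\sC\cdot\sL=130\lambda-19\delta$ over each of its components.

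By \eqref{eq:line}, a multiple of $\sC+\sL-4H^2$ is rationally equivalent to a
cycle supported in fibres. Each fibre has class group of rank $1$. For a nodal
fibre, this holds because projection from the node identifies its blowup with the
blowup of a smooth quadric threefold along an elliptic quartic. Hence
\[
\sC+\sL\equiv4H^2+kHf
\]
for some $k\in\mathbb Q$. Put $d'=H^2\cdot\sL$. Intersecting this relation with
$H^2$, $\sL$ and $\sC$, and using Lemma \ref{lem:numbers}(i) and (ii), we get
\begin{align*}
d+d'&=8s+4k,\\
\sC\cdot\sL+d'+2s&=4d'+k,\\
\sC\cdot\sL+7d-24s+14\lambda-2\delta&=4d+15k.
\end{align*}
The first two equations give $\sC\cdot\sL=22s+13k-3d$. The third then gives
$k=7\lambda-\delta-s$. With Lemma \ref{lem:numbers}(iii) we conclude that
\[
\sC\cdot\sL=13(7\lambda-\delta)+3(3s-d)=130\lambda-19\delta.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:main}
The slope of $\Mbar_{12}$ equals $130/19$, and it is attained by the divisor of
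Proposition \ref{prop:class}. For rational $\alpha\in[0,1]$, the class
$K_{\Mbar_{12}}+\alpha\delta$ is $\mathbb Q$-effective exactly when
$\alpha\ge1/10$, and big exactly when $\alpha>1/10$.
\end{theorem}
\begin{proof}
By Proposition \ref{prop:class} and \eqref{eq:FP}, the class
$130\lambda-19\delta$ is $\mathbb Q$-effective. By Proposition \ref{prop:lower},
no class of smaller slope is, so $130\lambda-19\delta$ is not big. On the stack we
have $K_{\Mbar_{12}}+\alpha\delta=13\lambda-(2-\alpha)\delta$, which has slope
$130/19$ for $\alpha=1/10$. The remaining assertions follow because $\lambda$ is
big.
\end{proof}

\begin{remark}
The log canonical model $\Mbar_{12}(\alpha)$ is thus birational to $\Mbar_{12}$
for $\alpha>1/10$, of smaller dimension for $\alpha=1/10$, and empty below this
value. We have not determined the dimension of $\Mbar_{12}(1/10)$, nor whether
the support of the divisor in Proposition \ref{prop:class} is irreducible.
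\end{remark}

\end{document}
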